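\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bv}{\mathbf v}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lab}{\operatorname{lab}}

\begin{document}
\title[Fat hyperbolic sets are blenders]{Fat hyperbolic sets are blenders outside a set of infinite codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

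\begin{abstract}
Let $\Lambda$ be a hyperbolic basic set of a $C^r$ endomorphism or diffeomorphism $T$, $1\le r\le\infty$, in any dimension. Let $E^c$ be its stable bundle, or the weak part of a dominated splitting of that bundle. We show that if the topological pressure of $\log|\det DT|_{E^c}|$ is positive, then $\Lambda$ is a blender for all nearby maps outside a closed set of infinite codimension. If the pressure is negative, $\Lambda$ is not a blender. No linearity, conformality or bunching is assumed. This proves a conjecture of Berger, and we also prove its version for parablenders. As consequences, volume expanding hyperbolic attractors have non-empty interior outside a set of infinite codimension, and heterodimensional cycles of any coindex through such sets $\Lambda$ can be made robust by $C^r$-small perturbations.
\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic set of a non-invertible map may overlap itself, and the overlaps can make it as large as the ambient space. The standard examples are the solenoidal attractors of
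\begin{equation}\label{solenoid}
T(x,y)=(E(x),C(y)+f(x)),\qquad (x,y)\in\mathbb T^u\times\R^d,
\end{equation}
where $E$ is a linear expanding map, $C$ is a linear contraction and $|\det E\det C|>1$. For $u=d=1$ and generic $f$, the SRB measure is absolutely continuous \cite{Ts} and has a Sobolev density \cite{AGT}. The attractor has interior points when the contraction is weak enough \cite{BKRU}. Bocker and Bortolotti \cite{BB} proved the Sobolev regularity for $u\ge d$ under an additional bound on $\|C\|$. They deduced that the attractor generically has non-empty interior when the Sobolev exponent exceeds $(u+d)/2$. See \cite{Re,GPU} for more recent work on \eqref{solenoid}.

The question behind these results makes sense for every hyperbolic set: when do its local unstable manifolds fill an open set, in a way that survives perturbation? Such sets are the blenders of Bonatti and D\'iaz \cite{BD1}. Berger conjectured (see \cite{Bi}) that a basic set of an endomorphism is a blender, outside a set of maps of infinite codimension, as soon as its entropy exceeds the stable dimension times the strongest contraction exponent. He made the same conjecture for parablenders \cite{Be,BCP}.

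Three partial answers are known. Moreira and Silva \cite{MS} obtained blenders by smooth perturbations of horseshoes whose weak stable direction is one-dimensional. Avila, Crovisier and Wilkinson \cite{ACW} treated higher dimensional weak directions for affine horseshoes of large entropy, which they reach by $C^1$ perturbations. Biebler \cite{Bi}, following \cite{MU}, obtained positive Lebesgue measure instead of an open set for certain classes of maps. Here we give the general answer, with the sharp threshold.

Let $M$ be a closed manifold, $1\le r\le\infty$, and let $\Lambda$ be a basic set of $T\in C^r(M,M)$ near which $T$ is a local diffeomorphism. We fix a dominated splitting
$$
E^u\oplus E^c\oplus E^{ss},\qquad \text{of dimensions } u,\quad d\ge1,\quad s\ge0,
$$
where $E^c\oplus E^{ss}$ is the stable bundle. The choice $s=0$ is always available. Put $\varphi=\log|\det DT|_{E^c}|$ and let $P(\varphi)=\sup_\mu\,(h_\mu+\int\varphi\,d\mu)$ be its topological pressure. The size $\delta$ of local invariant manifolds is a sufficiently small fixed number, and $\Lambda_{T'}$ denotes the continuation of $\Lambda$.

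We say that $\Lambda$ is a \textbf{blender} if there is $z\in\Lambda$ such that every disk $C^1$-close to $W^{ss}_\delta(z)$ meets $W^u_\delta(\Lambda_{T'})$, for every $T'$ that is $C^1$-close to $T$. For $s=0$ this says that $W^u_\delta(\Lambda_{T'})$ contains a fixed neighborhood of $z$. The property is $C^1$-open.

A $C^r$ family is a $C^r$ map $(a,z)\mapsto T_a(z)$ with $a\in[0,1]^k$. A closed subset of an open set $\cU\subset C^r(M,M)$ has \textbf{infinite codimension} if, for every $k\ge0$, it is avoided by an open and dense set of $C^r$ families in $\cU$.

\begin{maintheorem}\label{A}
If $P(\varphi)>0$, there is a $C^1$-neighborhood $\cU\subset C^r(M,M)$ of $T$ in which the maps $T'$ such that $\Lambda_{T'}$ is not a blender form a closed set of infinite codimension. If $P(\varphi)<0$, then $\Lambda$ is not a blender.
\end{maintheorem}

Berger's entropy condition implies $P(\varphi)>0$, so the case $s=0$ contains his conjecture on blenders. For diffeomorphisms, Theorem \ref{A} extends the result of \cite{MS} to every $d$. We do not treat the critical case $P(\varphi)=0$.

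\begin{maincorollary}\label{B}
Let $r\ge2$ and let $\Lambda$ be a hyperbolic attractor whose SRB measure has positive sum of Lyapunov exponents, for instance a volume expanding one. Then for all $T'$ near $T$ outside a closed set of infinite codimension, $\Lambda_{T'}$ is the closure of its interior, and it contains a ball that remains in the attractor under $C^1$-small perturbations.
\end{maincorollary}

This applies near every map \eqref{solenoid} with $|\det E\det C|>1$, whatever $u$, $d$ and $C$. Genericity refers to the space of all maps: our perturbations do not preserve the form \eqref{solenoid}.

Heterodimensional cycles of coindex one can be made robust by $C^1$ perturbations \cite{BD2} and by $C^r$ perturbations \cite{LT}. Theorem \ref{A} gives a $C^r$ criterion for every coindex $d$.

\begin{maincorollary}\label{C}
Let $T$ be a diffeomorphism with $P(\varphi)>0$, and let $\Lambda'$ be a hyperbolic periodic orbit of stable dimension $s$. Suppose that $W^s(\Lambda')\cap W^u(\Lambda)$ and $W^u(\Lambda')\cap W^s(\Lambda)$ are non-empty. Then $T$ is a $C^r$-limit of diffeomorphisms for which both intersections are $C^1$-robustly non-empty.
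\end{maincorollary}

Parablenders are defined in Section 2.1. In the next statement, the $k-k_0$ additional parameters express the infinite codimension in Berger's second conjecture.

\begin{maintheorem}\label{D}
Let $s=0$, let $r_0\le r$ and $k_0\le k$ be non-negative integers, and put $\nu=\binom{k_0+r_0}{r_0}$. If $P(\nu\varphi)>0$, there is a $C^1$-neighborhood $\cU$ of $T$ such that, for an open and dense set of $C^r$ families in $\cU$, the set $\Lambda$ is a parablender of order $r_0$ in the first $k_0$ parameters at every $a\in[0,1]^k$.
\end{maintheorem}

The general scheme, a Marstrand-type estimate followed by a random perturbation that creates a recurrent compact set, is due to Moreira and Yoccoz \cite{MY} and was used in \cite{MS}. Our second moment computation follows the transversality method of \cite{PS}. There are three new points.
\begin{itemize}
\item We apply the second moment estimate to the images of a single, very small ball. The recurrent set is then a finite union of balls, and the shape of their images plays no role. This removes the need for conformality.
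\item We use many independent subsystems, so that the estimate holds for all balls and all parameters at once. This gives the infinite codimension.
\item We perturb by random polynomial shears, which absorb the dependence on the shape of the strong stable disks.
\end{itemize}

The paper is organized as follows. Section 2 contains the definitions and two explicit statements, Theorems \ref{T1} and \ref{T2}. Section 3 describes the graphs that are iterated and states two Main Estimates, which are proved in Section 4. Theorems \ref{T1} and \ref{T2} are proved in Section 5, and the results above in Section 6.

\section{Definitions and statements}

\subsection{Basic sets and parablenders}

Let $\Lambda=T(\Lambda)$ be compact, let $\hat\Lambda$ be the space of full orbits $\hat z=(z_l)_{l\in\mathbb Z}$ in $\Lambda$, and let $\hat T$ be the shift. The set $\Lambda$ is \emph{basic} if it is transitive, there is a hyperbolic splitting over $\hat\Lambda$, and every full orbit that stays near $\Lambda$ belongs to $\hat\Lambda$. We use the following classical facts \cite{HPS,Ru1,Ru2,QZ}.
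\begin{itemize}
\item The map $\hat T$ has the shadowing property and is a finite-to-one factor of an irreducible subshift of finite type.
\item Each $\hat z$ has a continuation for $T'$ that is $C^1$-close to $T$. The splitting, the pressure and the local invariant manifolds vary continuously.
\item The manifold $W^u_\delta(\hat z,T')$ consists of the points with a pre-orbit $\delta$-close to the continuation of $\hat z$. In a $C^r$ family it depends in a $C^r$ way on the parameter, with bounds that are uniform along pre-orbits.
\end{itemize}
We write $W^u_\delta(\Lambda_{T'})$ for the union of these manifolds.

Let $s=0$ and regard $\R^{k_0}$ as a subspace of $\R^k$. Families are extended to a neighborhood of the cube. The set $\Lambda$ is a \textbf{parablender} of order $r_0$ at $a$ if there is a non-empty open set of $r_0$-jets at $0$ of maps $\R^{k_0}\to M$ with the following property. For every family $(T'_a)$ that is $C^r$-close to $(T_a)$ and every $a'$ close to $a$, each of these jets is the jet of a map $b\mapsto \zeta(b)\in W^u_\delta(\hat z,T'_{a'+b})$, for some $\hat z$ independent of $b$.

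\subsection{Codifying the dynamics}

We use coordinates $z=(x,y,w)\in\R^u\times\R^d\times\R^s$, maximum norms, and the induced operator norms. Fix $0<\varrho\le 1/100$ and put $Q=\{|z|\le\varrho\}$. The graph of a linear map $\pi:\R^s\to\R^{u+d}$ is the $s$-plane of \emph{slope} $\pi$. A pair formed by a point and such a plane is written $(\xi,\eta)$, where
$$
\xi=(x,\pi),\qquad \eta=(y,w).
$$
Put $\tilde Q=\{|\xi|,|\eta|\le\varrho\}$. A local diffeomorphism $F$ induces a map $\tilde F$ on pairs.

A \textbf{target} is the graph $\Delta\subset Q$ of a $C^1$ map $\Delta:\{|w|\le\varrho\}\to\R^{u+d}$ with $\|D\Delta\|\le\varrho$. Its \emph{lift} is the set of its tangent planes, a subset of $\tilde Q$. Its \emph{label} is the $y$-coordinate of $\Delta(0)$. When $s=0$, the variables $w$ and $\pi$ are absent and a target is just a point. The reader may keep this case in mind.

\begin{definition}\label{system}
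Let $0<p<1$ and $\kappa\ge1$, and let $A\subset\R^k$ be a closed cube. Consider an alphabet
$$
\cA=\{0,*\}\sqcup\cA_0\sqcup\cA_1\sqcup\dots\sqcup\cA_\kappa,\qquad \#\cA_j=L .
$$
A \textbf{$(p,\kappa)$-system} consists, for $i\in\cA$ and $a\in A$, of a compact set $V_i\subset Q$ and a diffeomorphism $F_i$ defined near $V_i$, with $F_i(V_i)\subset Q$ and $C^\infty$ in $(a,z)$. Let $\tilde V_i$ be the set of pairs over $V_i$ that $\tilde F_i$ sends into $\tilde Q$. We require constants $\lambda>1$ and $J$ with
\begin{equation}\label{fat}
J\ge\lambda^{-d},\qquad LJ\ge\lambda^p,
\end{equation}
such that the following hold for all $i$ and $a$.
\begin{enumerate}
\item[(H1)] There is $\Phi_i=(\Phi_i^u,\Phi^s_i):\tilde Q\to\frac14\tilde Q$, smooth also in $a$, such that $\tilde F_i$ sends $(\xi,\eta)\in\tilde V_i$ to $(\xi',\eta')$ if and only if $(\xi,\eta')=\Phi_i(\xi',\eta)$. It is $\frac1{10}$-Lipschitz, and $\|\partial_{\xi'}\Phi_i^u\|,\|\partial_\eta\Phi_i^s\|\le\frac12\lambda^{-p}$.
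\item[(H2)] $\|DF_i\|<\lambda$ and $\|(DF_i)^{-1}\|<\lambda$ on $V_i$.
\item[(H3)] If two points of $V_i$ satisfy $|w-w'|\le\frac12|(x,y)-(x',y')|$, so do their images.
\item[(H4)] If $DF_i$ sends a $d$-plane contained in $\{dw=0\}$ into the cone $\{|dx|\le|d\eta|\}$, then the plane and its image are graphs over the $y$-space, and the induced map of $\R^d$ has $|\det|\ge2^dJ$.
\item[(H5)] If $z\in V_i$ has $|y|\le\frac34\varrho$ and $F_i(z)$ lies on a target $\Delta'$, there is a target $\Delta\subset V_i$ through $z$ with $F_i(\Delta)\subset\Delta'$. There are constants $\frac1{10}=B_2\le B_3\le\cdots$ such that $\|D^l\Delta'\|\le2B_l$ for all $l\ge2$ implies $\|D^l\Delta\|\le B_l$ for all $l\ge2$.
\end{enumerate}
\end{definition}

A target with $\|D^l\Delta\|\le B_l$ for all $l\ge2$ is called \emph{regular}.

\subsection{The recurrence condition}

We modify a system in two ways. First, given $t=(t_i)$ with $t_i\in\R^d$ and $|t_i|\le\varrho/20$, we replace $F_i$ by $F_i+(0,t_i,0)$. We always take $t_i=0$ for $i\in\{0,*\}\cup\cA_0$. An \emph{orbit of type} $\bv=i_1\cdots i_n$ is a sequence $z_0,\dots,z_n$ with $z_{l-1}\in V_{i_l}$ and $z_l=F_{i_l}(z_{l-1})+(0,t_{i_l},0)$. We write $z_0\in V_\bv$ and $z_n=F_\bv(z_0)$. Lifted orbits are defined in the same way, with $\tilde V_i$ and $\tilde F_i$.

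Second, let $\cC_m$ be the set of words formed by $*$ followed by $m-1$ letters of $\cA_0$. Let $\cP$ be the space of polynomial maps $\R^s\to\R^{u+d}$ of degree less than $R$, with the $C^R$ norm on $\{|w|\le\varrho\}$. Given $\tau_\bc\in\cP$ for each $\bc\in\cC_m$, a \textbf{block} is a map $F_{\bv\bc}$, where $\bv$ does not contain $*$, followed by the shear
$$
(x,y,w)\mapsto((x,y)+\tau_\bc(w),w).
$$
A set of targets is \textbf{recurrent} for a collection of maps if each of its elements contains the image of one of its elements under one of the maps.

\begin{theorem}\label{T1}
Given $p\in(0,1)$ and integers $q,d\ge1$ and $k\ge0$, there are $\kappa$ and $R$ with the following property. For every $(p,\kappa)$-system, every $0<\sigma\le\varrho/20$ and every large $m$, one can choose $|t_i|\le\sigma$ and $\|\tau_\bc\|\le2\lambda^{-qm}$ so that, for each $a\in A$, some non-empty $C^1$-compact set $\cK$ of targets is recurrent for a finite collection of blocks.

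Moreover, some $C^1$-neighborhood of $\cK$ is recurrent for all $C^1$-small perturbations of these blocks. When $s=0$, the perturbations need only be $C^0$-small.
\end{theorem}

\begin{theorem}\label{T2}
Let $(T_a)$ be a $C^\infty$ family such that $T_{a_0}$ has a basic set with $P(\varphi)>0$. There is $p\in(0,1)$ such that, for every $\kappa$, there are an integer $N$, a chart, a cube $A$ centered at $a_0$, and a $(p,\kappa)$-system with $F_i=T_a^N$ satisfying:
\begin{enumerate}
\item[(R1)] the sets $V_i$ are pairwise disjoint, and $T_a^l(V_i)\cap Q=\emptyset$ for $0<l<N$;
\item[(R2)] every concatenation of segments $(z,T_az,\dots,T_a^{N-1}z)$ with $z\in\bigcup V_i$ stays $\delta/3$-close to an orbit in $\hat\Lambda_{T_a}$.
\end{enumerate}
The same $p$, $N$, chart and cube serve for all $C^\infty$ families that are $C^2$-close to $(T_a)$.
\end{theorem}

It is essential that $p$ does not depend on $\kappa$.

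\section{Description of the vertical graphs}

Fix a $(p,\kappa)$-system and $\sigma$. The letter $K$ denotes constants that may depend on them, but not on $m$, $a$, $t$ or the words.

\subsection{Pulling back graphs}

A \textbf{vertical graph} $\Gamma\subset\tilde Q$ is the graph $\xi=\psi(\eta)$ of a $1$-Lipschitz $C^1$ map on $\{|y|\le\frac34\varrho,\ |w|\le\varrho\}$. The \emph{horizontal distance} from $(\xi,\eta)$ to $\Gamma$ is $|\xi-\psi(\eta)|$.

\begin{lemma}\label{pull}
Let $\Gamma$ be a vertical graph and $\bv$ a word of length $n\ge1$.
\begin{enumerate}
\item For each $|\eta_0|\le\varrho$ there is a unique lifted orbit of type $\bv$ that starts over $\eta_0$ and ends on $\Gamma$. Its points are $\frac{10}9$-Lipschitz in $t$ and $K$-Lipschitz in $a$.
\item The starting points form a $\frac1{10}$-Lipschitz $C^1$ graph $\bv^*\Gamma$, on which $|\xi|\le\varrho/4$.
\item A lifted orbit of type $\bv$ that ends at horizontal distance $e$ from $\Gamma$ starts at horizontal distance at most $\lambda^{-pn}e$ from $\bv^*\Gamma$.
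\item Any two points of $F_\bv(V_\bv)$ satisfy $|\eta-\eta'|\le\lambda^{-pn}+|x-x'|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbit solves
$$
(\xi_{l-1},\eta_l)=\Phi_{i_l}(\xi_l,\eta_{l-1})+(0,(t_{i_l},0)),\qquad \xi_n=\psi(\eta_n).
$$
The right side is a $\frac1{10}$-contraction of the unknowns $\xi_0,\dots,\xi_{n-1},\eta_1,\dots,\eta_n$. This gives (1) and (2).

For (3) it suffices to take $n=1$. Compare the orbit with the one that starts over the same $\eta_0$ and ends on $\Gamma$. Their differences satisfy $|d\xi_1|\le e+|d\eta_1|\le e+\frac1{10}|d\xi_1|$, so $|d\xi_0|\le\frac12\lambda^{-p}\cdot\frac{10}9e$.

Exchanging the roles of $\xi$ and $\eta$, the images of the sets $\{\eta=\text{const}\}$ are $\frac1{10}$-Lipschitz graphs over $\xi$, at mutual distance at most $2\varrho\lambda^{-pn}$. Applying this to lifts that end with slope zero gives (4).
\end{proof}

A vertical graph $\Gamma$ is \textbf{foliated} if each of its points with $|y|\le\varrho/2$ lies on the lift of a target, this lift being contained in $\Gamma$. These targets are the \emph{leaves} of $\Gamma$. We write $\lab_\Gamma(\eta)$ for the label of the leaf through the point over $\eta$. Along a leaf, $Dy(w)$ is a component of $\psi(y(w),w)$. So leaves are obtained by solving an ordinary differential equation along rays, they are unique, and $\lab_\Gamma$ is $C^1$.

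\begin{lemma}\label{compare}
\begin{enumerate}
\item Let the lift of a target $\Delta$ lie in a vertical graph, and let the lift of a target $\Delta'$ lie within horizontal distance $e$ of it. If their labels are $y$ and $y'$, then $\|\Delta-\Delta'\|_{C^1}\le2(e+|y-y'|)$.
\item For foliated graphs, $|\lab_\Gamma(\eta)-y|\le\varrho^2$. When $(\eta,\psi)$ is replaced by $(\eta',\psi')$, the quantity $\lab_\Gamma(\eta)-y$ changes by at most $3\varrho(|\eta-\eta'|+\sup|\psi-\psi'|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mu=\sup_w|y(w)-y'(w)|$. Over each $w$, the $\xi$-coordinates of the two lifts differ by at most $e+\mu$. Integrating the slopes gives $\mu\le|y-y'|+\varrho(e+\mu)$, and the claim follows.

(2) Along the ray $\theta\mapsto\theta w$, $0\le\theta\le1$, the $y$-coordinate of the leaf has speed at most $\varrho^2$. Put $D=|\eta-\eta'|$ and $e=\sup|\psi-\psi'|$. Let $\mu$ be the maximum of $D$ and the distance between the two solutions. Their velocities differ by at most $\varrho(\mu+e+D)$. Hence $\mu\le D+\varrho(\mu+e+D)$, and $\varrho(\mu+e+D)\le3\varrho(D+e)$.
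\end{proof}

Let $\Gamma$ be foliated and $|y|\le\varrho/2$. Take the lifted orbit of type $\bv$ that starts over $(y,0)$ and ends on $\Gamma$. Define $g^\Gamma_\bv(y)$ as the label of the leaf through its endpoint.

\begin{lemma}\label{labels}
The graph $\bv^*\Gamma$ is foliated, and $g^\Gamma_{\bv'\bv}=g^\Gamma_\bv\circ g_{\bv'}^{\bv^*\Gamma}$. The map $g_\bv^\Gamma$ is $C^1$ and injective, with $|g^\Gamma_\bv|\le\varrho/3$ and $|\det Dg^\Gamma_\bv|\ge J^{|\bv|}$.
\end{lemma}

\begin{proof}
By (H5), each point of $\bv^*\Gamma$ with $|y|\le\frac34\varrho$ lies on a leaf that is mapped into a leaf of $\Gamma$. This gives the first two assertions, and reduces the others to words of one letter.

Endpoints have $|y|\le\frac3{10}\varrho$, so $|g^\Gamma_\bv|\le\varrho/3$. Two distinct points with $w=0$ have distinct images, which satisfy the inequality in (H3). As the images lie on $\Gamma$, they also satisfy $|x-x'|\le|\eta-\eta'|$. It follows that $|\eta-\eta'|=|y-y'|>0$. By Lemma \ref{compare}(2), their labels differ by at least $\frac12|y-y'|$. This proves injectivity, and together with (H4) it gives the bound on the determinant.
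\end{proof}

\subsection{The scales}

Choose successively integers $q_1,q_2,q_3,\kappa$ and $R\ge2$ with
\begin{gather*}
pq_1\ge3q,\qquad pq_2\ge d(q_1+3q),\qquad q_3=3q+3(q_1+q_2+1),\\
\kappa p/2>(k+d)q_3,\qquad pR\ge q_3 .
\end{gather*}
They depend only on $p,q,d,k$. For large $m$, put $\ell=q_1m$, $n=q_2m$, $n_*=\ell+n+m$, and
$$
\alpha=\lambda^{-qm},\qquad\beta=\alpha^3,\qquad\gamma=\beta\lambda^{-3n_*}=\lambda^{-q_3m},\qquad\Theta=\lambda^{pm/2}.
$$
By \eqref{fat},
\begin{equation}\label{scales}
\lambda^{-p\ell}\le\beta,\qquad (LJ)^nJ^\ell\beta^d\ge1 .
\end{equation}
We shall use the words $0^\ell\bb\bc$ of length $n_*$, where $\bb\in\cA_j^n$ for some $1\le j\le\kappa$ and $\bc\in\cC_m$.

\begin{lemma}\label{cross}
Consider an orbit of type $\bv$, $|\bv|=n_*$, for the parameter $a$. Suppose that it starts at $z_0$ with $w=0$ and $|y|\le\varrho/2$, and ends at $z$ with $|x|\le\varrho/2$. If $|a'-a|\le\gamma$ and a target $\Delta$ passes within $\gamma$ of $z$, then some orbit of type $\bv$ for $a'$ starts in $\{w=0\}$ within $\beta$ of $z_0$ and ends on $\Delta$.
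\end{lemma}

\begin{proof}
The orbit lies in $\frac12Q$. By (H2), the orbit of $z_0$ for $a'$ stays within $K\lambda^{n_*}\gamma$ of it. Take the ball around $z_0$ in $\{w=0\}$ of radius $K'\lambda^{2n_*}\gamma=K'\beta\lambda^{-n_*}$, where $K'$ is a large constant. Its iterates stay within $KK'\beta$ of the orbit, so the ball is contained in $V_\bv$ for $a'$.

By (H2) and (H3), its image contains a $\frac12$-Lipschitz graph $w=\omega(x,y)$ over a ball of radius $K'\lambda^{n_*}\gamma$. The center of this graph is within $K\lambda^{n_*}\gamma$ of $z$. If $K'$ is large, $\Delta\circ\omega$ is a contraction of that ball into itself. Its fixed point gives the intersection with $\Delta$.
\end{proof}

\subsection{The Main Estimates}

Let $\Gamma$ be a foliated graph, $|y_0|\le\frac25\varrho$ and $1\le j\le\kappa$. Choose $\bb\in\cA_j^n$ and $y\in B(y_0,\beta)$ uniformly at random. Let $\phi$ be the density of $g^\Gamma_{0^\ell\bb}(y)$, and put $I_j(\Gamma,y_0)=\int\phi^2$.

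\begin{proposition}[First Main Estimate]\label{first}
Let the $t_i$, $i\in\cA_j$, be independent and uniform in $\{|t_i|\le\sigma\}$, and suppose that $\Gamma$ does not depend on them. Then $\mathbb E\,I_j(\Gamma,y_0)\le K$.
\end{proposition}

Put $\Gamma_a=(0^\ell)^*\{\xi=0\}$. This graph does not depend on $t$. Its leaves are regular, and we denote by $\Delta_y$ the leaf with label $y$. For $\tau\in\cP$ with $\|\tau\|\le\alpha$, the targets $\Delta_y-\tau$ are the leaves of a foliated graph $\Gamma_a-\tau$. It is the image of $\Gamma_a$ under the lift of a shear close to the identity.

For $\bc\in\cC_m$ define
$$
G_\bc(a,y_0)=\bigcup_{j=1}^\kappa\ \bigcup_{\bb\in\cA_j^n}F_{0^\ell\bb\bc}\big(V_{0^\ell\bb\bc}\cap\{w=0,\ |y-y_0|\le\beta\}\big).
$$
Let $\omega_\bc(y)$ be the probability that $\Delta_y-\tau$ meets $G_\bc(a,y_0)$, for $\tau$ uniform in $\{\|\tau\|\le\alpha\}$.

\begin{proposition}[Second Main Estimate]\label{second}
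Fix $t$, $a$, $y_0$ and $|y_*|\le\frac25\varrho$. Let the $\tau_\bc$ be independent and uniform in $\{\|\tau\|\le2\alpha\}$. If $\Delta$ is a regular target with $\|\Delta-\Delta_{y_*}\|_{C^0}\le9\beta$, then
$$
\mathbb P\Big(\dist\big(\Delta-\tau_\bc,\,G_\bc(a,y_0)\big)>\gamma/2\ \text{ for all }\bc\Big)\le\exp\Big(-2^{-\dim\cP}\sum_\bc\omega_\bc(y_*)\Big).
$$
\end{proposition}

\section{Proof of the Main Estimates}

\subsection{First Main Estimate}

\begin{proof}[Proof of Proposition \ref{first}]
Write $\phi=L^{-n}\sum_\bb\phi_\bb$, where $\phi_\bb$ is the density for a fixed word $\bb$. By Lemma \ref{labels}, $\phi_\bb\le J^{-\ell-n}(2\beta)^{-d}$. By \eqref{scales}, the diagonal terms contribute at most $1$ to $\int\phi^2$.

Let $\bb\ne\bb'$. Write $0^\ell\bb=\bv_1i\,\bv$ and $0^\ell\bb'=\bv_1'i'\bv$, where $i\ne i'$ and $\bv$ is the longest common suffix. Put $\Gamma'=\bv^*\Gamma$, or $\Gamma'=\Gamma$ if $\bv$ is empty. For independent uniform $y,y'\in B(y_0,\beta)$, let
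$$
Y=g^{\Gamma'}_{\bv_1i}(y),\qquad Y'=g^{\Gamma'}_{\bv_1'i'}(y').
$$
These variables have bounded densities $\chi$ and $\chi'$. The injective map $g_\bv^\Gamma$ pushes them forward to $\phi_\bb$ and $\phi_{\bb'}$. Therefore
\begin{equation}\label{pair}
\int\phi_\bb\phi_{\bb'}\le J^{-|\bv|}\int\chi\chi'=J^{-|\bv|}\lim_{\epsilon\to0}(2\epsilon)^{-d}\,\mathbb P_{y,y'}(|Y-Y'|\le\epsilon).
\end{equation}

Now fix $y$, $y'$ and all the translations except $t_i$. Consider the lifted orbit of type $0^\ell\bb$ from $(y,0)$ to $\Gamma$. Let $(\xi_l,\eta_l)$ be its point just after the displayed letter $i$. Then $Y=\lab_{\Gamma'}(\eta_l)$, so $Y-t_i$ is the sum of two terms:
\begin{itemize}
\item the $y$-component of $\Phi_i^s(\xi_l,\eta_{l-1})$, which is $\frac19$-Lipschitz in $t_i$ by Lemma \ref{pull}(1);
\item the difference between $\lab_{\Gamma'}(\eta_l)$ and the $y$-component of $\eta_l$, which is $3\varrho\cdot\frac{20}9$-Lipschitz in $t_i$ by Lemmas \ref{pull}(1) and \ref{compare}(2).
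\end{itemize}
Thus $Y-t_i$ is $\frac14$-Lipschitz in $t_i$. So is $Y'-t_{i'}$, by the same argument. It follows that the set of $t_i$ with $|Y-Y'|\le\epsilon$ has diameter at most $4\epsilon$, and hence probability at most $(2\epsilon/\sigma)^d$.

By \eqref{pair}, Fatou's lemma and Fubini's theorem, $\mathbb E\int\phi_\bb\phi_{\bb'}\le\sigma^{-d}J^{-|\bv|}$. The proportion of pairs with $|\bv|=l$ is at most $L^{-l}$. Hence
\[
\mathbb E\,I_j\le1+\sigma^{-d}\sum_{l\ge0}(LJ)^{-l}\le K.\qedhere
\]
\end{proof}

\subsection{Second Main Estimate}

\begin{proof}[Proof of Proposition \ref{second}]
Put $f=\Delta-\Delta_{y_*}$. Both targets are regular, so interpolation between $C^0$ and $C^{2R}$ gives $\|f\|_{C^R}\le K\beta^{1/2}=K\alpha^{3/2}$.

Fix $\bc$ with $\omega_\bc(y_*)>0$. Consider all the points where the targets $\Delta_{y_*}-\tau$, $\|\tau\|\le\alpha$, meet $G_\bc(a,y_0)$. They lie in $F_\bc(V_\bc)$. By Lemma \ref{pull}(4), any two of them satisfy
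$$
|w-w'|\le\lambda^{-pm}+\varrho|w-w'|+2\alpha,
$$
so $|w-w'|\le4\lambda^{-pm}$. Let $w_\bc$ be the $w$-coordinate of one of these points, and let $f_\bc\in\cP$ be the Taylor polynomial of $f$ at $w_\bc$. For large $m$ we have $\|f_\bc\|\le\alpha$, and at all these points
$$
|f-f_\bc|\le K\alpha^{3/2}\lambda^{-pRm}\le\gamma/2 .
$$

Suppose that $\tau_\bc=f_\bc+\tau$, where $\|\tau\|\le\alpha$ and $\Delta_{y_*}-\tau$ meets $G_\bc(a,y_0)$. Then
$$
\Delta-\tau_\bc=(\Delta_{y_*}-\tau)+(f-f_\bc)
$$
passes within $\gamma/2$ of $G_\bc(a,y_0)$. The set of such $\tau_\bc$ is a translate, contained in $\{\|\tau\|\le2\alpha\}$, of the set that defines $\omega_\bc(y_*)$. So it has probability $2^{-\dim\cP}\omega_\bc(y_*)$. The proposition follows by independence.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

\subsection{Proof of Theorem \ref{T1}}

Let $A_m$ be a $\gamma$-net of $A$ and $Z$ a $\beta$-net of $\{|y|\le\frac25\varrho\}$, with $\#(A_m\times Z)\le K\lambda^{(k+d)q_3m}$.

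\smallskip\noindent\emph{Step 1: the choice of $t$.}
For $(a,y_0)\in A_m\times Z$, let $\bar I_j$ be the average of $I_j(\bc^*(\Gamma_a-\tau),y_0)$ over $\bc\in\cC_m$ and $\|\tau\|\le\alpha$. These graphs do not depend on $t$, and $\bar I_j$ depends only on the $t_i$ with $i\in\cA_j$. So $\bar I_1,\dots,\bar I_\kappa$ are independent. By Proposition \ref{first} and Markov's inequality,
$$
\mathbb P\big(\min_j\bar I_j>\Theta\big)\le(K/\Theta)^\kappa=K^\kappa\lambda^{-\kappa pm/2}.
$$
Since $\kappa p/2>(k+d)q_3$, for large $m$ we can fix $t$ such that $\min_j\bar I_j\le\Theta$ for all $(a,y_0)\in A_m\times Z$.

\smallskip\noindent\emph{Step 2: the successor of a ball.}
Fix $(a,y_0)$, and $j$ with $\bar I_j\le\Theta$. By the Cauchy--Schwarz inequality, the support of a probability density $\phi$ has measure at least $1/\int\phi^2$. Apply $g_\bc^{\Gamma_a-\tau}$ to this support and use Lemma \ref{labels}. We find that the set of $|y|\le\frac25\varrho$ for which $\Delta_y-\tau$ meets $G_\bc(a,y_0)$ has measure at least $J^m/I_j(\bc^*(\Gamma_a-\tau),y_0)$. Averaging over $\tau$, summing over $\bc$ and using Jensen's inequality,
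$$
\int_{|y|\le\frac25\varrho}\sum_\bc\omega_\bc(y)\,dy\ge\frac{L^{m-1}J^m}{\Theta}\ge\frac\Theta L .
$$
So there is $y_*$ with $\sum_\bc\omega_\bc(y_*)\ge\Theta/L$. Choose $y_1=y_1(a,y_0)\in Z$ within $\beta$ of $y_*$.

For $y\in Z$, let $\cK(a,y)$ be the set of regular targets within $C^0$-distance $7\beta$ of $\Delta_y$. It is $C^1$-compact. By Lemma \ref{compare}(1), the elements of $\cK(a,y_1)$ are within $9\beta$ of $\Delta_{y_*}$.

\smallskip\noindent\emph{Step 3: the choice of the $\tau_\bc$.}
For every $l$, the set $\cK(a,y_1)$ is bounded in $C^l$. It therefore has a $\gamma/2$-net for the $C^0$ distance with at most $\exp(K\gamma^{-s/l}+K\log\gamma^{-1})$ elements \cite{KT}. Take $l$ with $q_3s/l<p/2$, so that this number is $\exp(o(\Theta))$.

By Proposition \ref{second}, each element of the net has failure probability at most $\exp(-\Theta/K)$. Summing over the net and over $A_m\times Z$, we can fix the $\tau_\bc$ so that the following holds.
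\begin{equation}\label{near}
\text{For all } (a,y_0)\text{ and }\Delta\in\cK(a,y_1),\text{ some }\bc\text{ has }\dist(\Delta-\tau_\bc,G_\bc(a,y_0))\le\gamma .
\end{equation}

\smallskip\noindent\emph{Step 4: recurrence.}
Let $a'\in A$, and take $a\in A_m$ with $|a'-a|\le\gamma$. Let $\Delta\in\cK(a,y_1)$ and let $\bc$ be given by \eqref{near}. The graph $\Delta-\tau_\bc$ is $C^1$-close to $\Delta_{y_1}$, so it is a target, and its derivatives of order $l\ge2$ are bounded by $2B_l$. By Lemma \ref{cross}, some orbit of type $0^\ell\bb\bc$ for $a'$ starts in $\{w=0,\ |y-y_0|\le2\beta\}$ and ends on $\Delta-\tau_\bc$.

Applying (H5) along this orbit, we obtain a regular target $\Delta^0$, with label within $2\beta$ of $y_0$, that the corresponding block maps into $\Delta$. By Lemma \ref{pull} and \eqref{scales}, the lift of $\Delta^0$ is within horizontal distance $\varrho\lambda^{-p\ell}+K\gamma\le\beta$ of $\Gamma_a$. Lemma \ref{compare}(1) gives
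\begin{equation}\label{margin}
\|\Delta^0-\Delta_{y_0}\|_{C^1}\le6\beta .
\end{equation}
In particular $\Delta^0\in\cK(a,y_0)$.

The self-map $y_0\mapsto y_1(a,y_0)$ of the finite set $Z$ has a periodic orbit $Z'$. Every element of $Z'$ is the successor of an element of $Z'$. Hence $\cK=\bigcup_{y\in Z'}\cK(a,y)$ is recurrent for the parameter $a'$.

\smallskip\noindent\emph{Step 5: persistence.}
Now $m$ and $a'$ are fixed, and only finitely many blocks are involved. If $s=0$, then $\cK$ is a finite union of cubes. By \eqref{margin}, each of its points is the image of an interior point of $\cK$ under a local homeomorphism. By compactness and a degree argument, this persists on a neighborhood of $\cK$ under $C^0$-small perturbations.

In general, let $\Delta'$ be within $\epsilon$ of some $\Delta\in\cK$ in the $C^1$ norm. Let $H$ be the block of Step 4, so that $H(\Delta^0)\subset\Delta$. Let $H'$ be $C^1$-close to $H$, at a distance much smaller than $\epsilon$. If $\epsilon$ is small, the implicit function theorem gives a target $\Delta'^0$, $C^1$-close to $\Delta^0$, with $H'(\Delta'^0)\subset\Delta'$. The estimates are uniform because $\cK$ is compact.

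Let $z$ be the point of $\Delta'^0$ with $w=0$. Let $\Delta''$ be the translate of $\Delta$ in the $(x,y)$-direction that passes through $H(z)$. Then $\|\Delta''-\Delta'\|_{C^1}\le3\epsilon$. The pull-back $\Delta''^0$ of $\Delta''$ by $H$ passes through $z$, is regular, and is close to $\Delta^0$. By \eqref{margin}, it belongs to $\cK$.

Since $B_2=\frac1{10}$, the lift of $\Delta''-\tau_\bc$ lies in a vertical graph whose function $\psi$ depends only on $w$. The lift of $F_{0^\ell\bb\bc}(\Delta'^0)$ is within horizontal distance $4\epsilon$ of this graph. The targets $\Delta'^0$ and $\Delta''^0$ have the same label, so Lemmas \ref{pull}(3) and \ref{compare}(1) give
$$
\|\Delta'^0-\Delta''^0\|_{C^1}\le8\epsilon\lambda^{-pn_*}<\epsilon .
$$
Thus the $\epsilon$-neighborhood of $\cK$ is recurrent for the perturbed blocks. \qed

\subsection{Proof of Theorem \ref{T2}}

The construction is a variant of Katok's horseshoes \cite{Ka}, in which each branch visits the box only once. Write $T=T_{a_0}$, and let $S_n$ denote Birkhoff sums.

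\begin{lemma}\label{returns}
Let $\phi:\hat\Lambda\to\R$ be continuous, with $P(\phi)>0$ and $S_n\phi<0$ for large $n$. There are $p_0,\delta_0>0$ and $\hat o\in\hat\Lambda$ with the following property. For every neighborhood $O$ of $\hat o$, there are arbitrarily large $N$ and finite sets $S\subset O\cap\hat T^{-N}O$ such that:
\begin{enumerate}
\item distinct $\hat z,\hat z'\in S$ satisfy $\max_{0\le l\le N}\dist(z_l,z_l')>\delta_0$;
\item $\dist(z_l,o_0)>\delta_0$ for $\hat z\in S$ and $0<l<N$;
\item $\#S\cdot\min_Se^{S_N\phi}\ge e^{p_0N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the finite-to-one coding, which preserves entropy and pressure. The pressure is the growth rate of the weighted count of loops at a fixed symbol. Sorting loops by their Birkhoff sums, we find a length $n$, a number $\Xi<1$ and a set $\mathcal B$ of loops of length $n$ such that $e^{S_n\phi}\ge\Xi$ on their cylinders and $\#\mathcal B\cdot\Xi>2$. Remove one loop from $\mathcal B$. Then $\#\mathcal B\cdot\Xi>1$ still holds, and the subshift of concatenations of loops of $\mathcal B$ has smaller entropy than $\Lambda$. So it projects to a compact invariant set $\Lambda_1\ne\Lambda$.

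Fix $\mathbf g\in\mathcal B$. Let $\mathbf h$ be a loop that contains a word whose cylinder projects outside $\Lambda_1$. The sequence $\cdots\mathbf g\mathbf g\,\mathbf h\,\mathbf g\mathbf g\cdots$ codes an orbit $\hat o$ that is asymptotic to $\Lambda_1$ in both directions, and we may assume that $o_0\notin\Lambda_1$. The point $o_0$ is not periodic. Hence it lies at positive distance from $\Lambda_1\cup\{o_l:l\ne0\}$.

Take $B<\#\mathcal B$ with $B\,\Xi>1$. There is $\delta_1>0$ such that, for arbitrarily large $i$, at least $B^i$ sequences in $\mathcal B^{\mathbb Z}$ code $(i,\delta_1)$-separated points of $\hat\Lambda$ for $\hat T^n$. Given a large integer $e$, cut from each of them the word $\bv$ formed by the loops in positions $-e,\dots,i+e$. Consider the sequences
$$
\cdots\mathbf g\mathbf g\,\mathbf h\,\mathbf g^e\,\bv\,\mathbf g^e\,\mathbf h\,\mathbf g\mathbf g\cdots .
$$
Place time $0$ in the first $\mathbf h$ and time $N$ in the second, at the position corresponding to $o_0$. Let $S$ be the set of the orbits coded in this way.

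If $e$ is large, then $S\subset O\cap\hat T^{-N}O$, and (1) holds with $\delta_0$ depending only on $\delta_1$. At each time $0<l<N$, the sequence agrees on a long window with a concatenation of loops of $\mathcal B$, or with the code of $\hat o$ at a non-zero time. This gives (2), after decreasing $\delta_0$ independently of $O$. Finally, $\#S\cdot\min e^{S_N\phi}$ is at least $(B\,\Xi)^i$ times a constant depending on $e$. So (3) holds for large $i$, with $p_0=\frac1{2n}\log(B\,\Xi)$.
\end{proof}

Apply the lemma to $\varphi$.

\smallskip\noindent\emph{The chart.}
The map $\tilde T$ induced on $s$-planes preserves the set $\{E^{ss}(z):z\in\Lambda\}$. There it acts on the fibers by $\pi\mapsto DT\circ\pi\circ(DT|_{E^{ss}})^{-1}$, which is expanding by domination. So this set is hyperbolic for $\tilde T$, and the fibers are unstable directions.

The local stable manifold of $E^{ss}(o_0)$ is a smooth graph over $W^s_{\rm loc}(o_0)$, formed by the tangent planes to the strong stable leaves. These leaves therefore form a smooth foliation of $W^s_{\rm loc}(o_0)$. Choose a chart centered at $o_0$ in which they are the planes $\{x=0,\ y=\text{const}\}$, and in which $E^u(\hat o)$ and $E^c(\hat o)$ are the $x$-space and the $y$-space. The stable and unstable spaces of $\tilde T$ at the origin are then $\{d\xi=0\}$ and $\{d\eta=0\}$.

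\smallskip\noindent\emph{The branches.}
Choose $\varrho$ small, then $O$ small, then $N$ large. Let $\hat z\in S$. By the standard boundary value problem along a hyperbolic orbit \cite{Sh}, each $(\xi',\eta)\in\tilde Q$ determines a unique $\tilde T$-orbit of length $N$ that stays $O(\varrho)$-close to the lift of $\hat z$, starts with the coordinate $\eta$ and ends with the coordinate $\xi'$. It depends smoothly on the data. This defines $\Phi$, and we let $V$ be the projection to $Q$ of the set of starting points. Properties (1) and (2) of Lemma \ref{returns} give (R1), and shadowing gives (R2).

Use charts adapted to the splitting along $\hat z$. The difference of two such orbits evolves under linear maps that are $O(\varrho)$-close to the block diagonal derivative. Hence the cones around $E^u$ and $E^u\oplus E^c$ are contracted in forward time. The cones around $E^c\oplus E^{ss}$ and $E^{ss}$ are contracted in backward time. The same holds for the stable and unstable cones of $\tilde T$. We check the conditions in turn.

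(H1) By cone contraction, $\partial_\eta\Phi^u$ and $\partial_{\xi'}\Phi^s$ are as small as we wish. The other two partial derivatives are $O(e^{-cN})$, with $c>0$ depending only on $T$. The reference orbit starts and ends much closer to the origin than $\varrho$, so $\Phi(\tilde Q)\subset\frac14\tilde Q$.

(H2) This holds with $\lambda=e^{bN}$, where $b$ depends only on $T$. The map $T^N$ is injective on $V$, because two close orbit segments with the same endpoint coincide.

(H3) This is the contraction of the cone around $E^u\oplus E^c$.

(H4) All iterates of the plane lie both in the cone around $E^u\oplus E^c$ and in the stable cone. They are therefore close to $E^c$, except for a bounded number of times near the two ends. So (H4) holds with $2^dJ=\exp(\min_SS_N\varphi-p_0N/2)$. Increasing $b$, we have $J\ge\lambda^{-d}$.

(H5) The backward graph transform expands disks tangent to the cone around $E^{ss}$, and (H1) bounds the slope of the result by $\varrho/4$. This gives $\Delta$. If $\|D^2\Delta'\|\le1$, the lift of $\Delta'$ lies in a vertical graph. Lemma \ref{pull}(2), which uses only (H1), then gives $\|D^2\Delta\|\le\frac1{10}$. For $l\ge3$, differentiate $l$ times the relation $T^N(\Delta)\subset\Delta'$. The term $D^l\Delta'$ appears composed with the contraction along $\Delta$ and with the inverse of the map induced on normal spaces. By domination, $\|D^l\Delta\|\le\frac14\|D^l\Delta'\|+C_l$, where $C_l$ depends on the lower order bounds. This defines $B_l$ recursively.

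\smallskip
Given $\kappa$, split a subset of $S$ into an alphabet with $L=\lfloor(\#S-2)/(\kappa+1)\rfloor$. For large $N$, Lemma \ref{returns}(3) gives $LJ\ge e^{p_0N/4}$. So we can take any $p<\min\{1,\,c/b,\,p_0/(4b)\}$, independently of $\kappa$. All the estimates persist under $C^2$-small perturbations of $T$, with new constants $B_l$ for $l\ge3$. This gives the cube $A$ and the last assertion. \qed

\section{Genericity}

\subsection{Realizing the blocks}

\begin{lemma}\label{realize}
Let $r<\infty$ and $q=3r+2$, and consider a system given by Theorem \ref{T2}. Suppose that $|t_i|\le\sigma$ and $\|\tau_\bc\|\le2\lambda^{-qm}$. If $\sigma$ is small and $m$ is large, there is a $C^\infty$ family $(T_a^\sharp)$, as $C^r$-close to $(T_a)$ as we wish, such that for $a\in A$ every block is the restriction of an iterate of $T^\sharp_a$.
\end{lemma}

\begin{proof}
The sets $\mathcal V_i=\{(a,z):a\in A,\ z\in V_i\}$ are compact and disjoint. Near them, the map $\mathbf F(a,z)=(a,T_a^Nz)$ has derivative of norm less than $\lambda$, after rescaling the norm of $a$. So the analogous sets $\mathcal V_\bc$, $\bc\in\cC_m$, are $K^{-1}\lambda^{-m}$-separated.

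Take cut-off functions $\chi_i$, for $i\in\cA_1\cup\dots\cup\cA_\kappa$, equal to $1$ near $\mathcal V_i$. Take cut-off functions $\chi_\bc$ equal to $1$ on a $K^{-1}\lambda^{-m}$-neighborhood of $\mathcal V_\bc$, supported in a neighborhood of comparable size, with $\|D^l\chi_\bc\|\le K\lambda^{lm}$. All supports can be taken disjoint. By (R1), they can also be taken away from the intermediate iterates of the $V_i$, and from the $V_i$ with $i\in\{0\}\cup\cA_0$.

Regard $(0,t_i,0)$ and $(\tau_\bc(w),0)$ as vector fields in the chart, and put
$$
X_a=\sum_i\chi_i\,(T_a^N)^*t_i+\sum_\bc\chi_\bc\,(T_a^{Nm})^*\tau_\bc .
$$
Let $T_a^\sharp$ be the time-one map of $X_a$ followed by $T_a$.

On the support of $\chi_\bc$ we have $\|D^l\mathbf F^m\|\le K\lambda^{lm}$ and $\|(D\mathbf F^m)^{-1}\|\le K\lambda^m$. Hence the derivatives of order $l$ of $(DT_a^{Nm})^{-1}$ are bounded by $K\lambda^{(3l+1)m}$. The $C^r$ norm of $X$ in $(a,z)$ is therefore at most
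$$
K\sigma+K\lambda^{(3r+1)m}\lambda^{-qm}=K\sigma+K\lambda^{-m}.
$$
Points of $V_i$ move by at most $K\sigma$, and points of $V_\bc$ by at most $K\lambda^{(1-q)m}$. So they remain in the region where the corresponding cut-off equals $1$. Their next $N-1$, respectively $Nm-1$, iterates avoid the support of $X_a$.

Thus $(T_a^\sharp)^N=F_i+(0,t_i,0)$ on $V_i$ for $i\ne*$, and $(T^\sharp_a)^{Nm}$ is $F_\bc$ followed by the shear of $\tau_\bc$ on $V_\bc$.
\end{proof}

\subsection{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $P(\varphi)>0$, and let $\cU$ be a neighborhood on which the continuation exists and the pressure stays positive. The families that consist of blenders form an open set. To prove that they are dense, it suffices to approximate a $C^\infty$ family in the $C^r$ norm, for each finite $r\ge2$.

For each parameter $a_0$, take $p$ from Theorem \ref{T2}. Take $\kappa$ from Theorem \ref{T1} with $q=3r+2$, and then take the cube $A$ from Theorem \ref{T2}. Finitely many of these cubes cover $[0,1]^k$. We treat them one after the other. Each perturbation is chosen so small that it preserves the blenders already obtained and the systems on the remaining cubes.

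On one cube $A$, apply Theorem \ref{T1} and Lemma \ref{realize}. Fix $a\in A$, and let $T'$ be $C^1$-close to $T^\sharp_a$. Every target $\Delta^0$ near $\cK$ starts a sequence of targets $\Delta^l$ such that an iterate of $T'$, close to a block, maps $\Delta^{l+1}$ into $\Delta^l$. The images of the $\Delta^l$ in $\Delta^0$ are nested compact sets. A point in their intersection has an infinite pre-orbit that is close to a concatenation as in (R2). So $\Delta^0$ meets $W^u_\delta(\Lambda_{T'})$.

For $T'=T_a^\sharp$, the sequence can be taken in $\cK$. Let $\Delta\in\cK$ be a limit point of it. Then $\Delta$ contains a point $z$ whose full orbit stays near the basic set, so that $z\in\Lambda_{T^\sharp_a}$. All forward iterates of $\Delta$ stay close to the orbit of $z$ and are tangent to the strong stable cone. Hence $\Delta$ lies in the interior of $W^{ss}_\delta(z)$. Every disk that is $C^1$-close to $W^{ss}_\delta(z)$ contains a target near $\cK$. Thus $\Lambda_{T_a^\sharp}$ is a blender.

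Now suppose that $P(\varphi)<0$, and let $0<\epsilon<|P(\varphi)|/3$. In a chart, consider the small translates of a local strong stable disk. The set $W^u_\delta(\Lambda)$ is covered by the $T^n$-images of Bowen balls of radius $2\delta$, centered on a maximal $(n,\delta)$-separated set.

Suppose that a translate meets the image of the ball around $\hat z$. Pull back a slightly enlarged copy of the translate along this orbit. We obtain a disk that crosses a fixed disk through $z_0$ tangent to $E^u\oplus E^c$. The part of the latter disk that follows $\hat z$ for $n$ steps has a $T^n$-image of $(u+d)$-volume at most $Ke^{S_n\varphi(\hat z)+\epsilon n}$, if $\delta$ is small. The same bound holds for the measure of the set of translations for which the disk meets this image.

The sum of these bounds is at most $Ke^{(P(\varphi)+2\epsilon)n}$, which tends to zero. So almost every translate misses $W^u_\delta(\Lambda)$, and $\Lambda$ is not a blender.
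\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Take $s=0$. The SRB measure satisfies the entropy formula \cite{QZ}, so $P(\varphi)$ is at least the sum of its Lyapunov exponents. Thus Theorem \ref{A} applies. An attractor contains its local unstable manifolds, so a blender contains the required ball. The map is open near the attractor and transitive on it. Hence the interior of the attractor is forward invariant and dense in it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The two heteroclinic orbits accumulate only on $\Lambda\cup\Lambda'$. So we can perturb in a small ball around one point of each, independently. The dimensions of $W^u(\Lambda')$ and of a stable leaf of $\Lambda$ add up to $\dim M+d$. Their intersection can therefore be made transverse, and it is then robust.

Points with dense backward orbit are dense in $\Lambda$. After a second perturbation, $W^s(\Lambda')$ meets $W^u_\delta(z_1)$ for such a point $z_1$. We can also arrange that its tangent space at the intersection is transverse to the $(u+d)$-dimensional space of vectors whose backward iterates never enter the strong stable cone.

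Embed the map in a small family that translates this piece of $W^s(\Lambda')$ in all directions. Every nearby family has a parameter with an intersection of the same kind. By Theorem \ref{A}, we can take a nearby family that consists of blenders.

At that parameter, the backward iterates of the piece of $W^s(\Lambda')$ are $C^1$-asymptotic to the disks $W^{ss}_\delta(T^{-n}z_1)$. So they accumulate on the disk $W^{ss}_\delta(z)$ in the definition of a blender. Compact parts of $W^s(\Lambda')$ vary continuously in the $C^1$ topology. Hence $W^s(\Lambda')$ meets $W^u_\delta(\Lambda)$ robustly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Openness follows from the definition and the compactness of the cube. For density, start with a $C^\infty$ family in a neighborhood where $P(\nu\varphi)>0$. We make perturbations that are small in $C^{r'}$, for an arbitrary finite $r'\ge r_0+2$.

Let $\mathcal T_a$ be the map on $r_0$-jets at $0\in\R^{k_0}$ that sends the jet of $z(b)$ to the jet of $T_{a+b}(z(b))$. Its derivative is block triangular, with $\nu$ diagonal blocks equal to $DT_a$. So the jets of the continuations of the orbits of $\hat\Lambda$ form a hyperbolic set of $\mathcal T_a$. Its stable dimension is $\nu d$, and the logarithm of its stable Jacobian is cohomologous to $\nu\varphi$.

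Apply Lemma \ref{returns} to $\nu\varphi$, and construct the branches for $\mathcal T_a$ as in Section 5.2, with $s=0$. Properties (R1) and (R2) hold for the projections to $M$, because Lemma \ref{returns} concerns orbits in $M$.

We choose the coordinates as follows. Let $\bar a$ denote the first $k_0$ parameters. In a chart of $M$, represent the jet of $z(b)$ by the polynomial $\theta$ of degree at most $r_0$ such that $z(b)=\theta(\bar a+b)+o(|b|^{r_0})$. Then make a fixed affine change of coordinates adapted to the splitting. A translation in these coordinates is induced by a translation $z\mapsto z+\theta(\bar a)$ in the chart of $M$. The proof of Lemma \ref{realize}, with cut-offs equal to $1$ near the projections of the sets $\mathcal V_i$ and $\mathcal V_\bc$, therefore realizes the blocks by a perturbation of the family $(T_a)$.

By Theorem \ref{T1}, for each $a\in A$ we obtain an open set of jets that is recurrent for all maps $C^0$-close to $\mathcal T^\sharp_a$. This includes the jet maps, at parameters $a'$ close to $a$, of all $C^r$-close families $(T'_a)$. Each jet in this open set thus has a bounded pre-orbit, whose projection to $M$ follows some $\hat z$ by (R2).

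Let $z(b)$ represent such a jet. Let $\zeta(b)$ be its projection to $W^u_\delta(\hat z,T'_{a'+b})$ along a fixed transverse subspace. Then $\zeta(0)=z(0)$, and the pre-orbit of $\zeta(b)$ also has bounded jets.

Suppose that the two jets differ, and take a coefficient of lowest order at which they do. The differences of this coefficient along the two pre-orbits form a bounded backward orbit of $DT'_{a'}$. So the first difference is tangent to the unstable manifold. It also lies in the transverse subspace, and hence it vanishes, a contradiction.

Thus $\Lambda$ is a parablender at every $a\in A$. We pass from the cubes $A$ to $[0,1]^k$ as in the proof of Theorem \ref{A}.
\end{proof}

\begin{thebibliography}{BKRU}

\bibitem[ACW]{ACW} A. Avila, S. Crovisier, A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. 379 (2021).

\bibitem[AGT]{AGT} A. Avila, S. Gou\"ezel, M. Tsujii, \emph{Smoothness of solenoidal attractors}, Discrete Contin. Dyn. Syst. 15 (2006).

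\bibitem[BKRU]{BKRU} R. Bam\'on, J. Kiwi, J. Rivera-Letelier, R. Urz\'ua, \emph{On the topology of solenoidal attractors of the cylinder}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23 (2006).

\bibitem[Be]{Be} P. Berger, \emph{Generic family with robustly infinitely many sinks}, Invent. Math. 205 (2016).

\bibitem[BCP]{BCP} P. Berger, S. Crovisier, E. Pujals, \emph{Iterated functions systems, blenders, and parablenders}, in Recent Developments in Fractals and Related Fields, Birkh\"auser, 2017.

\bibitem[Bi]{Bi} S. Biebler, \emph{Almost blenders and parablenders}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem[BB]{BB} C. Bocker, R. Bortolotti, \emph{Regularity of the density of SRB measures for solenoidal attractors}, arXiv:1905.08344.

\bibitem[BD1]{BD1} C. Bonatti, L. J. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996).

\bibitem[BD2]{BD2} C. Bonatti, L. J. D\'iaz, \emph{Robust heterodimensional cycles and $C^1$-generic dynamics}, J. Inst. Math. Jussieu 7 (2008).

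\bibitem[GPU]{GPU} D. Galli, E. Passaglia, A. Ulliana, \emph{Geometric properties of higher dimensional solenoidal attractors}, arXiv:2607.27089.

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[Ka]{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem[KT]{KT} A. N. Kolmogorov, V. M. Tikhomirov, \emph{$\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces}, Uspekhi Mat. Nauk 14 (1959).

\bibitem[LT]{LT} D. Li, D. Turaev, \emph{Persistence of heterodimensional cycles}, Invent. Math. 236 (2024).

\bibitem[MU]{MU} E. Mihailescu, M. Urba\'nski, \emph{Transversal families of hyperbolic skew-products}, Discrete Contin. Dyn. Syst. 21 (2008).

\bibitem[MS]{MS} C. G. Moreira, W. L. L. R. Silva, \emph{On the geometry of horseshoes in higher dimensions}, arXiv:1210.2623.

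\bibitem[MY]{MY} C. G. Moreira, J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001).

\bibitem[PS]{PS} Y. Peres, B. Solomyak, \emph{Absolute continuity of Bernoulli convolutions, a simple proof}, Math. Res. Lett. 3 (1996).

\bibitem[QZ]{QZ} M. Qian, Z. Zhang, \emph{Ergodic theory for Axiom A endomorphisms}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[Re]{Re} H. Ren, \emph{A dichotomy for the dimension of SRB measure}, arXiv:2208.04576.

\bibitem[Ru1]{Ru1} D. Ruelle, \emph{Elements of Differentiable Dynamics and Bifurcation Theory}, Academic Press, 1989.

\bibitem[Ru2]{Ru2} D. Ruelle, \emph{Thermodynamic Formalism}, Addison-Wesley, 1978.

\bibitem[Sh]{Sh} L. P. Shilnikov, \emph{On a Poincar\'e--Birkhoff problem}, Math. USSR Sb. 3 (1967).

\bibitem[Ts]{Ts} M. Tsujii, \emph{Fat solenoidal attractors}, Nonlinearity 14 (2001).

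\end{thebibliography}

\end{document}
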